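\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\bA}{\mathbb A}

\title[The embedding dimension of simply connected complexes]
{The embedding dimension of simply connected complexes and topological manifolds}
\author{Claude}
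\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper, we show that the general position bound for embedding a homotopy type in Euclidean space can be lowered by any prescribed amount. For each $d$, if $n$ has enough ones in its binary expansion, then every simply connected finite complex of dimension at most $n$ is homotopy equivalent to a compact submanifold of $\R^{2n-d}$. Neither the condition on $n$ nor the one on the fundamental group can be dropped. The same argument embeds every finite $n$-dimensional Poincar\'e complex, and every closed topological $n$-manifold, in $S^{2n-d}$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine the sequences of dimensions along which the classical bound for embedding simply connected homotopy types can be improved without limit. Say that a finite complex \emph{embeds up to homotopy} in $\R^m$ if it is homotopy equivalent to a compact smooth submanifold of $\R^m$ of codimension zero. Let $h(n)$ be the least $m$ for which this holds for every simply connected finite complex of dimension at most $n$.

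Stallings and Wall showed that an $r$-connected $n$-complex embeds up to homotopy in $\R^{2n-r}$ when $r\leq n-3$ \cite{Stallings,WallThick}. Thus $h(n)\leq 2n-1$ for $n\geq4$. Connolly and Williams, and later Klein, gave homotopy theoretic criteria for going lower \cite{CW,KleinSphere}. In the other direction, an obstruction due to Peterson gives $h(n)\geq 2n-\alpha(n)$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$ \cite{Peterson}.

The same gap is familiar for manifolds. The embedding conjecture predicts that Whitney's $2n$ can be replaced by $2n-\alpha(n)+1$ for closed $n$-manifolds. Massey proved the corresponding vanishing of characteristic classes \cite{Massey}. For smooth manifolds, Brown proved the conjecture up to cobordism \cite{Brown}, and Cohen proved its analogue for immersions \cite{Cohen}. The general embedding theorems in the literature reach $2n-1$ and, under further hypotheses, $2n-2$ \cite{Bausum,Thomas}; see \cite[\S 2]{Skopenkov}. We prove the qualitative form of this prediction without assuming a smooth structure and, in the simply connected case, without assuming duality.

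\begin{thm}\label{Main}
For every $d\geq 0$ there is a number $C(d)$ such that the following hold whenever $\alpha(n)\geq C(d)$.
\begin{enumerate}
\item Every simply connected finite complex of dimension at most $n$ embeds up to homotopy in $\R^{2n-d}$.
\item Every connected finite Poincar\'e complex of formal dimension $n$ has a Poincar\'e embedding in $S^{2n-d}$. In particular, its Spivak fibration is stably equivalent to a fibration with fiber $S^{n-d-1}$.
\item Every closed topological or PL $n$-manifold has a locally flat embedding in $\R^{2n-d}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{Iff}
Along any sequence of dimensions, $2n-h(n)$ tends to infinity if and only if $\alpha(n)$ does.
\end{cor}

Parts (2) and (3) allow any fundamental group. Part (1) cannot: by a theorem of Bestvina, Kapovich and Kleiner, $(S^1\vee S^1)^n$ is not homotopy equivalent to a manifold of dimension less than $2n$ \cite{BKK}. We do not estimate $C(d)$, and we do not prove the embedding conjecture in its sharp form.

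The proof uses neither Cohen's theorem nor Brown--Gitler spectra. The obstruction to embedding is a quadratic function of a class in an $n$-th homotopy group. We show that it depends only on the image of that class in a bounded stage of a Goodwillie tower. We then show that what survives in the cohomology of such a stage lies in an unstable module generated in bounded degrees, and so vanishes in degree $n$. Kuhn used Goodwillie towers together with gaps in unstable modules to prove nonrealization theorems \cite{Kuhn}, and our computational input is a theorem of Kuhn and McCarty \cite{KM}.

\subsection{Organization of Paper}
In \S\ref{Obstruction}, we define the obstruction and state the vanishing theorem. In \S\ref{Review}, we recall the primary obstruction, which accounts for the appearance of $\alpha(n)$. In \S\ref{Algebra}, we prove a uniform finiteness property of unstable modules, and in \S\ref{Expansion}, we apply it to polynomial approximations of Postnikov towers. The vanishing theorem is proved in \S\ref{Vanishing}, and the embeddings are built in \S\ref{Embeddings}. A conjecture about the size of $C(d)$ is given in \S\ref{Sharp}.

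\subsection{Conventions and Notation}
We write $H$ for $H\F_2$, and homology has coefficients in $\F_2$ unless otherwise indicated. Limits and colimits of spaces and spectra are homotopy limits and colimits. A spectrum is $c$-connective if its homotopy vanishes below degree $c$. We put $D_rE=(E^{\wedge r})_{h\Sigma_r}$.

A local system on a space $X$ is a functor $\cL$ from $X$ to spectra, and $X^{\cL}$ denotes its colimit. A Borel spectrum is a spectrum with an action of $C_2$. A genuine $C_2$-spectrum is free if its geometric fixed points $\Phi$ vanish. Free spectra are equivalent to Borel spectra, and their fixed points are their homotopy orbits. We write $\sigma$ for the sign representation and $a\colon S^0\to S^\sigma$ for the inclusion. The norm $NE$ is the genuine form of $E\wedge E$, and $\Phi NE\simeq E$ \cite{HHR}.

A spectrum, Borel spectrum or local system is \emph{elementary} of length $\ell$ and height $q$ if it has a filtration with $\ell$ layers $\Sigma^jHU$, where $0\leq j\leq q$ and $U$ is a finite $\F_2$-vector space. The layers are required to be constant, with trivial action.

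\section{The Fundamental Obstruction}\label{Obstruction}

For a local system $\cL$ on $X$, define a genuine $C_2$-spectrum $Z(X,\cL)$ as the cofiber of the assembly map:
\[X^{N\cL}\to N(X^{\cL})\to Z(X,\cL).\]
Assembly is an equivalence on $\Phi$, so $Z(X,\cL)$ is free. Its underlying spectrum is the homology of $X\times X$ relative to the diagonal, with coefficients in the external square of $\cL$. Given $z\in\pi_n(X^\cL)$, let $\theta_m(z)$ be the composite
\[S^{n+n\sigma}\xrightarrow{Nz}N(X^\cL)\to Z(X,\cL)\xrightarrow{a^m}S^{m\sigma}\wedge Z(X,\cL).\]
By freeness, we may regard this as an element
\[\theta_m(z)\in\pi_{2n-m}(O_m),\qquad O_m=\big(S^{(m-n)(\sigma-1)}\wedge Z(X,\cL)\big)_{hC_2}.\]
When $z$ is the normal invariant of a closed smooth manifold, this is dual to the stable form of Haefliger's deleted product obstruction \cite{HaefligerStable}. For obstructions of this kind for complexes, see \cite{KleinSphere,Thickenings}.

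Call $(X,\cL)$ \emph{admissible} if $X$ is a connected finite complex, the fibers of $\cL$ are connective with finitely generated homotopy groups, and every loop in $X$ acts on the fiber by $\pm1$ up to homotopy.

\begin{thm}\label{Key}
For every $d\geq0$ there is a number $C$ such that $\theta_{2n-d}(z)=0$ for every admissible pair $(X,\cL)$, every $n$ with $\alpha(n)\geq C$, and every $z\in\pi_n(X^\cL)$.
\end{thm}

We first reduce to a question with finite coefficients. Consider the Borel spectrum
\[E(X,\cL)=\tau_{\leq d+1}\big(Z(X,\cL)/2^{d+1}\big).\]
Its homotopy groups are finite and are killed by $2^{2d+2}$. Filtering them by powers of $2$ and then by the augmentation ideal of $\F_2[C_2]$, we see that it is elementary of height $d+1$, with length depending only on $d$.

\begin{lemma}\label{Finite}
Let $m=2n-d$. If $\theta_{m-1}(z)$ is sent to zero by the map on homotopy orbits induced by $Z(X,\cL)\to E(X,\cL)$, then $\theta_m(z)=0$.
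\end{lemma}

\begin{proof}
The truncation does not change $\pi_{d+1}$ of the homotopy orbits. The hypothesis therefore says that $\theta_{m-1}(z)$ is divisible by $2^{d+1}$ in $\pi_{d+1}(O_{m-1})$. There is a cofiber sequence
\[Z(X,\cL)\to O_{m-1}\xrightarrow{a}\Sigma O_m,\]
and $a\theta_{m-1}(z)=\theta_m(z)$. The cokernel of the first map on $\pi_{d+1}$ is filtered by subquotients of groups $H_p(C_2;-)$ with $1\leq p\leq d+1$. It is thus killed by $2^{d+1}$.
\end{proof}

\section{Review of the Primary Obstruction}\label{Review}

Let $F(p)$ be the free unstable module over the Steenrod algebra on a class of degree $p$. We use three standard facts from \cite[Chapter 1]{Schwartz}. Submodules of finitely generated unstable modules are finitely generated. If $Sq_0x=Sq^{|x|}x$, then $F(p)/Sq_0F(p)\cong\Sigma F(p-1)$ for $p\geq1$. Finally, $F(1)$ has basis $x^{2^i}$, $i\geq0$, and $F(p)\cong(F(1)^{\otimes p})^{\Sigma_p}$.

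\begin{lemma}\label{Digits}
We have $\dim F(p)^n\leq p!$, and $F(p)^n=0$ if $\alpha(n)>p$.
\end{lemma}

\begin{proof}
The dimension counts the ways of writing $n$ as an unordered sum of $p$ powers of $2$. Each arises from the binary expansion by splitting a summand in half $p-\alpha(n)$ times.
\end{proof}

Peterson's condition is that if $X$ embeds up to homotopy in $\R^m$, then $\chi(Sq^i)$ vanishes on $\tilde H^p(X)$ for $p+2i\geq m$ \cite{Peterson}. This is the Alexander dual of instability in the complement. For an $n$-complex and $m=2n-d$, it concerns only operations from degrees $p\leq d$ to degrees between $n-d$ and $n$. Lemma \ref{Digits} shows that these all vanish when $\alpha(n)$ is large. When $\alpha(n)$ is small they need not.

\begin{prop}\label{Lower}
For $n\geq2$, we have $h(n)\geq 2n-\alpha(n)$.
\end{prop}

\begin{proof}
If $n$ is a power of $2$, then $\chi(Sq^{n-2})$ is nonzero on $H^2(\mathbb CP^{n/2})$. Otherwise, let $X$ be the smash product of the spaces $\R P^{2^i}$, as $2^i$ runs through the binary expansion of $n$. This is simply connected, and $\chi(Sq^{n-\alpha(n)})$ takes its bottom class, of degree $\alpha(n)$, to its top class.
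\end{proof}

Corollary \ref{Iff} follows from this and Theorem \ref{Main}.

\section{Boundedly Presented Unstable Modules}\label{Algebra}

Our bounds must not depend on the size of $X$. To arrange this, we treat all examples at once. Fix a set $I$. A \emph{family} is a collection of objects indexed by $I$, and a number attached to a family is \emph{bounded} if it has a bound independent of the index.

\begin{lemma}\label{Coherent}
For every $q$ there is a $q'$ such that the kernel of any map between finite sums of modules $F(p)$, $p\leq q$, is generated in degrees at most $q'$.
\end{lemma}

\begin{proof}
Let $P=\bigoplus_{p\leq q}F(p)$, and let $\Lambda$ be its finite ring of endomorphisms. The functor $\Hom_\Lambda(-,P)$ identifies the opposite of the category of finitely generated projective $\Lambda$-modules with the category of retracts of finite sums of copies of $P$. The kernel in question is therefore $\Hom_\Lambda(M,P)$ for some finite $\Lambda$-module $M$.

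By Lemma \ref{Digits}, the homogeneous pieces $P^n$ fall into finitely many isomorphism classes of $\Lambda$-modules. Each unstable module $\Hom_\Lambda(P^n,P)$ is a submodule of a finite sum of copies of $P$. Hence they are all generated in degrees at most some $q'$. In particular, the inclusion $P^n\to P$, viewed as an element of degree $n$, can be written as $\sum_j s_jx_j$. Here the $s_j$ are Steenrod operations, and the $x_j\in\Hom_\Lambda(P^n,P)$ have degree at most $q'$. For any $x\in\Hom_\Lambda(M,P^n)$, we then have $x=\sum_js_j(x_j\circ x)$.
\end{proof}

Let $\cM$ be the abelian category of families of graded modules over the Steenrod algebra, each bounded below and of finite type. Let $\cB_0\subset\cM$ consist of the families $\{\Sigma^{-s}M_i\}$ in which $M_i$ is the cokernel of a map between finite sums of modules $F(p)$, $p\leq q$, for some $s$ and $q$ independent of $i$. Let $\cB$ consist of the families having a finite filtration with quotients in $\cB_0$. Every family in $\cB$ is generated in bounded degrees.

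\begin{lemma}\label{BClosed}
The subcategory $\cB$ is closed under shifts, kernels, cokernels, extensions and tensor products.
\end{lemma}

\begin{proof}
We begin with $\cB_0$. The module $\Sigma F(p)$ is cyclic, hence finitely presented as an unstable module. So $s$ can always be increased, and $\cB_0$ is closed under shifts. Consider a map between modules with presentations $P_1\to P_0$ and $P_1'\to P_0'$, and lift it to $P_0\to P_0'$. Its cokernel is presented by $P_0\oplus P_1'\to P_0'$. Its kernel is the cokernel of
\[\ker(P_1\oplus P_1'\to P_0')\to\ker(P_0\oplus P_1'\to P_0'),\]
and both terms are presented in bounded degrees by two applications of Lemma \ref{Coherent}.

For tensor products it suffices to see that $M=F(p)\otimes F(p')$ is finitely generated when $p,p'\geq1$. Since $Sq_0(x\otimes y)=Sq_0x\otimes Sq_0y$, the quotient $M/Sq_0M$ embeds in
\[\big(\Sigma F(p-1)\otimes F(p')\big)\oplus\big(F(p)\otimes\Sigma F(p'-1)\big).\]
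It is finitely generated by induction, and lifts of its generators generate $M$.

It remains to treat the kernel and cokernel of a map $f\colon M\to L$ in $\cB$. Suppose first that $M\in\cB_0$. Choose $L'\subset L$ with a shorter filtration and with $L/L'\in\cB_0$. Then $M'=\ker(M\to L/L')$ lies in $\cB_0$. The kernel of $f$ is that of $M'\to L'$, and the cokernel is an extension of the cokernels of $M\to L/L'$ and $M'\to L'$. Induction on the length of $L$ settles this case. In general, let $M''\in\cB_0$ be the first stage of $M$, and apply induction on the length of $M$ to $M/M''\to L/f(M'')$.
\end{proof}

Let $\cW=\mathrm{Ind}(\cB)\subset\mathrm{Ind}(\cM)$. Equivalently, an ind-object $W$ lies in $\cW$ if every map to $W$ from an object of $\cM$ factors through an object of $\cB$.

\begin{prop}\label{WClosed}
The subcategory $\cW$ is closed under shifts, kernels, cokernels, extensions, tensor products and filtered colimits.
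\end{prop}

\begin{proof}
Maps of ind-objects can be represented levelwise, so only extensions need an argument. Let $0\to W'\to W\to W''\to0$ have its ends in $\cW$, and let $M\to W$ be given. Factoring $M\to W''$ through $B''\in\cB$ and pulling back, we may assume $W''=B''$. Since $B''$ is compact, we may enlarge $M$ so that it maps onto $B''$, with kernel $M'$. Factor $M'\to W'$ through $B'\in\cB$. Then $M\to W$ factors through the pushout $M\sqcup_{M'}B'$, which is an extension of $B''$ by $B'$.
\end{proof}

\section{The Polynomial Expansion of a Postnikov Tower}\label{Expansion}

A Postnikov tower is not the value of any evident functor of a spectrum. We will instead exhibit it as the value at the empty space of a functor on finite unbased spaces $T$. Everything in this section is a family. In particular, pro-objects are taken in categories of families, so that any reindexing is independent of the index in $I$.

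\subsection{General Results and Definitions}

Let $F$ be a family of homotopy functors from finite spaces to spectra or Borel spectra. It is \emph{polynomial} if its members are $r$-excisive for a single $r$. It has \emph{order $k$} if, for each member, there is a $c$ such that $F(T)$ is $(kt-c)$-connective whenever $T$ is $t$-connected and $t$ is large. We need the following from Goodwillie's calculus.

\begin{enumerate}
\item[(G1)] The $r$-excisive functors are closed under finite limits and all colimits. The smash product of an $r$-excisive and an $s$-excisive functor is $(r+s)$-excisive \cite[\S3]{CalcII}.
\item[(G2)] If $F$ has order $k>r$, then the universal $r$-excisive approximation $P_rF$ is zero. Hence all maps from $F$ to $r$-excisive functors are null, and uniquely so.
\item[(G3)] The functor $\Sigma^\infty\Omega^\infty$ maps to a tower $\cG_r$ with layers $D_r$. If $E$ is $s$-connective, $s\geq1$, then the fiber of $\Sigma^\infty\Omega^\infty E\to\cG_rE$ is $(r+1)s$-connective \cite{AhearnKuhn}.
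\end{enumerate}

For (G2), recall from \cite[\S1]{CalcIII} that $P_rF(T)$ is a sequential colimit. Its $i$-th term is a limit, over a product of $i$ punctured $(r+1)$-cubes, of values of $F$ on joins of $T$ with $i$ nonempty sets. The connectivity of this term grows like $(k-r)i$.

An \emph{expansion} of $F$ is a map from $F$ to a tower of polynomial functors $G_r$ such that the fiber of $F\to G_r$ has order $r$. We require each member of $G_r(\varnothing)$ to be bounded below, with homology of finite type. By (G2), the pro-object $\{G_r\}$ corepresents maps from $F$ to polynomial functors. It is therefore unique and functorial, and so is
\[\hat F=\{G_r(\varnothing)\}.\]

Call a pro-object $Q$ \emph{negligible} if $\tau_{\geq c}Q\to Q$ is a pro-equivalence for every $c$. Equivalently, the space of maps from $Q$ to any uniformly bounded above family is contractible. The second description shows that negligible objects are closed under finite and cofiltered limits. The first shows that they are closed under smash products with each other and with uniformly bounded below families. It also shows that if $Q$ is negligible, then $Q\wedge Q$ is negligible as a Borel object.

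We call $F$ \emph{convergent} if it has order $0$, the family $F(\varnothing)$ is uniformly bounded below, and $F$ has an expansion for which the cofiber of $F(\varnothing)\to\hat F$ is negligible. In that case every map from $F(\varnothing)$ to a uniformly bounded above family factors through some $G_r(\varnothing)$.

\begin{lemma}\label{Operations}
\mbox{}
\begin{enumerate}
\item Convergent functors are closed under fibers, cofibers, extensions and smash products, and $F\mapsto\hat F$ preserves these.
\item If $F$ is convergent with values in spectra, then $F\wedge F$ is convergent with values in Borel spectra.
\item Suppose that $F$ maps to a tower of convergent functors $F_b$, and that the fiber of $F\to F_b$ has order $b$ and is $b$-connective at $\varnothing$. Then $F$ is convergent, and $\hat F$ is the limit of the $\hat F_b$ in pro-objects.
\end{enumerate}
\end{lemma}

\begin{proof}
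After reindexing, a map of functors induces a map of expansions, and we take fibers or cofibers levelwise. By (G1), the tower $G_r\wedge G_r'$ is an expansion of $F\wedge F'$. Let $Q$ and $Q'$ be the negligible cofibers for $F$ and $F'$. The cofiber for $F\wedge F'$ is built from $Q\wedge F'(\varnothing)$, $F(\varnothing)\wedge Q'$ and $Q\wedge Q'$. In (2) it is built equivariantly from $C_{2+}\wedge F(\varnothing)\wedge Q$ and $Q\wedge Q$.

For (3), take a sufficiently high stage from the expansion of each $F_b$. By (G2) these form an expansion of $F$, and it corepresents the same functor as the limit of the expansions of the $F_b$. The cofiber of $F(\varnothing)\to\hat F_b$ is an extension of a negligible object by a $(b+1)$-connective one. The limit of these cofibers is thus negligible.
\end{proof}

The next lemma turns a $k$-invariant into a natural transformation.

\begin{lemma}\label{Extend}
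Let $F$ be convergent, and let $u\colon F(\varnothing)\to E$ be a map to a family of elementary spectra of bounded height. There is a polynomial functor $\bE$ of order $1$ and a map $F\to\bE$ whose value at $\varnothing$ is $u$.
\end{lemma}

\begin{proof}
Factor $u$ through $G(\varnothing)$ for a stage $G$ of the expansion. Since $\varnothing$ is initial, we can form
\[\bE(T)=\big(G(T)\sqcup_{G(\varnothing)}E\big)\wedge ST,\]
where $ST$ is the unreduced suspension, based at one pole. The first factor is polynomial of order $0$, and $\Sigma^\infty ST$ is $1$-excisive of order $1$. The natural map $S^0=S\varnothing\to ST$ gives $G\to\bE$.
\end{proof}

\subsection{The Cohomology of the Expansion}

For a convergent functor with values in spectra, put
\[\cH(F)=\{H^*G_r(\varnothing)\}\in\mathrm{Ind}(\cM).\]
This takes fiber sequences to long exact sequences and smash products to tensor products. It takes the limit in Lemma \ref{Operations}(3) to a filtered colimit.

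We use the following results of Kuhn and McCarty on the homology spectral sequence of the tower $\cG_rE$, whose $j$-th column is $H_*D_jE$.

\begin{thm}[Kuhn--McCarty]\label{KMthm}
\mbox{}
\begin{enumerate}
\item For every spectrum $E$, the image of $H^*E\to H^*\cG_2E$ is unstable.
\item Let $E=\bigvee_l\Sigma^{p_l}H$ be a finite sum with all $p_l\geq1$. Then the spectral sequence converges strongly, and $d^\rho$ vanishes on column $j$ whenever $\rho>j$. Column $j$ of $E^\infty$ is dual, as a module over the Steenrod algebra, to the exterior power $\Lambda^j\big(\bigoplus_lF(p_l)\big)$.
\end{enumerate}
\end{thm}

Part (1) is dual to the formula $d^1x=\sum_iQ^{i-1}(xSq^i)$ of \cite[Theorem 1.6]{KM}. Part (2) is \cite[Theorem 1.12 and Corollary 1.14]{KM}. There the pages are primitively generated, the differentials are derivations, and a primitive in column $2^s$ can support only $d^{2^s}$. The higher derived functors in their formula for $E^\infty$ vanish because $H^*E$ is free.

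\begin{prop}\label{EMspace}
Let $\bE$ be polynomial of order $1$. Suppose that each member of $E=\bE(\varnothing)$ is a finite sum of spectra $\Sigma^pH$, with $p\geq1$ and $p$ bounded. Then $\Sigma^\infty_+\Omega^\infty\bE$ is convergent, and $\cH(\Sigma^\infty_+\Omega^\infty\bE)\in\cW$.
\end{prop}

\begin{proof}
By (G1) and (G3), the tower $S^0\vee\cG_r\bE$ is an expansion with negligible cofiber at $\varnothing$. We claim that $H_*\cG_{2r}E$ and $\tilde H_*\Omega^\infty E$ have the same image in $H_*\cG_rE$. Take $x\in H_*\cG_{2r}E$, and suppose that $j\leq r$ is the first stage where it is nonzero. Its leading term in column $j$ supports no $d^\rho$ with $\rho\leq2r-j$, so it is a permanent cycle. Subtracting a class from $\Omega^\infty E$ increases $j$, and the claim follows.

Dually, the ind-object $\{H^*\cG_rE\}$ is isomorphic to the system of its images in $H^*\Omega^\infty E$. The $r$-th image is filtered by $\Lambda^jP$ for $j\leq r$, where $P=\bigoplus_lF(p_l)$ lies in $\cB$. Since $\Lambda^jP$ is the image of the sum of all permutations acting on $P^{\otimes j}$, it lies in $\cB$ by Lemma \ref{BClosed}.
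\end{proof}

A \emph{bounded tower} is a family of sequences $Y=Y_s\to\dots\to Y_0=*$ in which $Y_{i+1}$ is the fiber of a map $Y_i\to\Omega^\infty E_i$. Here $E_i$ is a finite sum of spectra $\Sigma^pH$ with $p\geq2$, and both $s$ and $p$ are bounded. There is no bound on the number of summands.

\begin{thm}\label{Sparse}
For every bounded tower $Y$ there is a family of functors $\bY$ from finite spaces to spaces such that $\bY(\varnothing)=Y$ and $\Sigma^\infty_+\bY$ is convergent. If $G_r$ is an expansion of $\Sigma^\infty_+\bY$, then for every $r$ there are bounded $r'$ and $C$ such that
\[H_nG_{r'}(\varnothing)\to H_nG_r(\varnothing)\]
is zero whenever $\alpha(n)>C$.
\end{thm}

\begin{proof}
We build $\bY_i$ inductively, with $\Sigma^\infty_+\bY_i$ convergent and $\cH(\Sigma^\infty_+\bY_i)\in\cW$. Let $\bY_0=*$. Given $\bY_i$, Lemma \ref{Extend} extends the next $k$-invariant to a map $\bY_i\to\mathbb K=\Omega^\infty\bE$. Let $\bY_{i+1}$ be its fiber, and consider the stages
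\[F_b=\Tot_b\Sigma^\infty_+(\bY_i\times\mathbb K^\bullet)\]
of the Eilenberg--Moore cobar construction \cite{Rector}. Each is a finite limit of smash products of $\Sigma^\infty_+\bY_i$ and copies of $\Sigma^\infty_+\mathbb K$. By Lemma \ref{Operations} and Propositions \ref{WClosed} and \ref{EMspace}, it is convergent and $\cH(F_b)\in\cW$.

We recall the usual connectivity estimate. For a local system $\cE$ on a $c$-connected space $K$, $c\geq1$, let $J\cE$ be the fiber of the map from $\cE$ to the constant system $K^\cE$. The functor $J$ raises connectivity by $c$. Take $K=\mathbb K(T)$, and let $\cE$ be the fiberwise suspension spectrum of the path fibration. The cobar construction comes from the resolution of $\cE$ by constant systems. So the fiber of $\Sigma^\infty_+\bY_{i+1}(T)\to F_b(T)$ is the colimit of $J^{b+1}\cE$ over $\bY_i(T)$, which is $(b+1)c$-connective. Since $\bE$ has order $1$ and $\mathbb K(\varnothing)$ is simply connected, Lemma \ref{Operations}(3) applies. As $\cW$ is closed under filtered colimits, this completes the induction.

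Now let $G_r$ be an expansion of $\Sigma^\infty_+\bY$. By adjunction, the map to $G_r$ factors as
\[\Sigma^\infty_+\bY\to\Sigma^\infty\Omega^\infty G_r\to\cG_2G_r\to G_r.\]
The functor $\cG_2G_r$ is polynomial, so some transition map to $G_r$ factors through it. By Theorem \ref{KMthm}(1), every $H^*G_r(\varnothing)$ has unstable image at a later stage.

Since $\cH(\Sigma^\infty_+\bY)\in\cW$, some transition map out of $H^*G_r(\varnothing)$ factors through a family $B\in\cB$. Suppose that $B$ is generated in degrees at most $C$. At a further stage $r'$, the image of $B$ is unstable and is generated in degrees at most $C$. By Lemma \ref{Digits}, it vanishes in every degree $n$ with $\alpha(n)>C$. Dualizing gives the result.
\end{proof}

\section{The Vanishing of the Obstruction}\label{Vanishing}

Fix $d$, and let $I$ be the set of equivalence classes of admissible pairs. A number is now bounded exactly when it has a bound depending only on $d$. We write $E=E(X,\cL)$.

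\subsection{Passage to a Bounded Tower}

\begin{lemma}\label{Ghost}
Let a Borel spectrum $A$ map to a tower $\dots\to A_1\to A_0$, with connective cofibers $Q_i$. Suppose that each $Q_{i+1}\to Q_i$ is zero on $H_p$ for $p\leq q+1$. Then every map from $A$ to an elementary Borel spectrum $E'$ of length $\ell$ and height $q$ extends over $A_{\ell(q+2)}$. The same holds without group actions.
\end{lemma}

\begin{proof}
The obstructions lie in $[Q_i,\Sigma E']$ and are compatible with the transition maps. It suffices to show that $q+2$ transitions kill any map to a layer $\Sigma^{j+1}HU$. The group $H^{j+1}((Q_i)_{hC_2};U)$ is filtered by subquotients of $H^{j+1-p}(C_2;H^p(Q_i;U))$, for $0\leq p\leq j+1$. Each transition is zero on these.
\end{proof}

\begin{prop}\label{Approx}
There are a bounded tower $Y$, an elementary local system $\cN$ on $Y$ of bounded length and height, and a map of pairs $(X,\cL)\to(Y,\cN)$, such that $Z(X,\cL)\to E$ extends over $Z(Y,\cN)$.
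\end{prop}

\begin{proof}
We first make the coefficients elementary. We have
\[Z(X,\cL/2^k)=Z(X,\cL)\wedge N(S^0/2^k),\]
and $S^0/2^{k+1}\to S^0/2^k$ has degree $2$ on the top cell. By Lemma \ref{Ghost}, the map to $E$ extends over $Z(X,\cL/2^k)$ for a bounded $k$. Since $E$ has height $d+1$, it then factors through $Z(X,\cL')$, where $\cL'=\tau_{\leq d+1}(\cL/2^k)$.

Loops act by signs on the homotopy groups of $\cL'$. The filtration of these groups by powers of $2$ therefore has constant quotients. This gives a tower
\[\cL'=\cL^\ell\to\dots\to\cL^0=0\]
of bounded length, in which $\cL^{l+1}$ is the fiber of a map from $\cL^l$ to a constant system $\Sigma^{j+1}HU$, with $0\leq j\leq d+1$. Such a map is the same as a map of spectra $X^{\cL^l}\to\Sigma^{j+1}HU$.

Next we approximate $X$. Put $Y_0=*$, and given $X\to Y_i$, let $Y_{i+1}$ be the fiber of the tautological map
\[Y_i\to Y_i/X\to\prod_{p=2}^{d+3}K\big(H_p(Y_i,X),p\big).\]
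The space $X$ lifts canonically to $Y_{i+1}$. The fiber of $X\to Y_0$ is connected. If the fiber of $X\to Y_i$ is connected, then $\pi_2(Y_i,X)\to H_2(Y_i,X)$ is onto by the relative Hurewicz theorem, and so the fiber of $X\to Y_{i+1}$ is connected too. Thus $H_p(Y_i,X)=0$ for $p\leq1$, and
\[H_p(Y_{i+1},X)\to H_p(Y_i,X)\]
is zero for all $p\leq d+3$.

Let $\cE$ be a local system on some $Y_i$ having a bounded number of constant connective layers. The cofiber of $X^\cE\to Y_i^\cE$ is filtered by the smash products of $Y_i/X$ with those layers. A composite of boundedly many transitions is therefore zero on its homology through degree $d+3$. By Lemma \ref{Ghost}, the $k$-invariants of $\cL'$ extend, one after another, to bounded stages. We obtain an elementary system $\cN$ on a bounded stage, restricting to $\cL'$.

Finally, let $Q_i$ be the cofiber of $X^\cN\to Y_i^\cN$. The underlying cofiber of $Z(X,\cL')\to Z(Y_i,\cN)$ is built from $Q_i\wedge Y_i^\cN$, from $X^\cN\wedge Q_i$, and from the suspension of the corresponding cofiber for $\cN\wedge\cN$. It is connective, and boundedly many transitions kill its homology through degree $d+3$. One more application of Lemma \ref{Ghost} finishes the proof.
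\end{proof}

\subsection{Proof of Theorem \ref{Key}}

Take $(Y,\cN)$ from Proposition \ref{Approx} and $\bY$ from Theorem \ref{Sparse}. We extend $\cN$ to a local system $\bL$ on $\bY$. By this we mean a functor on the category of pairs $(T,y)$ with $y\in\bY(T)$. Its colimits form a functor $\bY^\bL$ of $T$.

Suppose that the $l$-th stage of $\cN$ has been extended to $\bL^l$, with $\bY^{\bL^l}$ convergent. Lemma \ref{Extend} extends the next $k$-invariant to a map $\bY^{\bL^l}\to\bE_l$. Let $\bL^{l+1}$ be the fiber of the adjoint map $\bL^l\to\bE_l$, and put $\bA_l=\Sigma^{-1}\bE_l$. There is a fiber sequence
\[\Sigma^\infty_+\bY\wedge\bA_l\to\bY^{\bL^{l+1}}\to\bY^{\bL^l}.\]
The functor $\bA_l$ is its own expansion, so Lemma \ref{Operations} lets the induction continue. In the end, $V=\bY^\bL$ is convergent. It has a bounded number of layers $\Sigma^\infty_+\bY\wedge\bA_l$, and each $\bA_l(\varnothing)$ is of the form $\Sigma^jHU$ with $0\leq j\leq d+1$.

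\begin{lemma}\label{Thin}
For every stage $V\to G$ of an expansion, there is a bounded $C$ such that $\pi_nV(\varnothing)\to\pi_nG(\varnothing)$ is zero whenever $\alpha(n)\geq C$.
\end{lemma}

\begin{proof}
Call a tower of families of spectra \emph{sparse} if, for every stage, there are a bounded later stage and a bounded $C$ such that the transition is zero on $\pi_n$ for $\alpha(n)\geq C$. This is a property of the pro-object. It is closed under extensions, by composing two transitions. We have $\pi_n(A\wedge\Sigma^jHU)=H_{n-j}(A)\otimes U$, and $\alpha(n-j)\geq\alpha(n)-j$. Theorem \ref{Sparse} therefore shows that each layer of $\hat V$ is sparse. Hence $\hat V$ is sparse, and $V(\varnothing)\to G(\varnothing)$ factors through every later stage.
\end{proof}

Now consider $Z=Z(\bY,\bL)$ as a functor to Borel spectra. It is the cofiber of $\bY^{\bL\wedge\bL}\to V\wedge V$. The target is convergent by Lemma \ref{Operations}(2). The source has a finite equivariant filtration with layers
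\[\Sigma^\infty_+\bY\wedge\bA_l\wedge\bA_l\quad\text{and}\quad C_{2+}\wedge\Sigma^\infty_+\bY\wedge\bA_l\wedge\bA_{l'},\]
so it too is convergent. Hence $Z$ is convergent, and the map $Z(Y,\cN)\to E$ factors as
\[Z(\varnothing)\to W(\varnothing)\to E.\]
Here $Z\to W$ is a map to an $r$-excisive functor, and $r$ is bounded. We regard $Z$ and $W$ as functors to free genuine spectra. Then $W$ is still $r$-excisive.

Let $V\to G$ be a stage of the expansion whose fiber has order $r+1$. The fiber of $NV\to NG$ has order $r+1$ both on underlying spectra and on geometric fixed points. These two functors commute with $P_r$ and jointly detect zero. By (G2), the composite $NV\to Z\to W$ therefore factors through $NG$.

Evaluate at $\varnothing$. For $z\in\pi_n(X^\cL)$, the composite
\[S^{n+n\sigma}\xrightarrow{Nz}N(X^\cL)\to Z(X,\cL)\to W(\varnothing)\]
factors through the norm of the image of $z$ in $\pi_nG(\varnothing)$. By Lemma \ref{Thin}, that image is zero when $\alpha(n)\geq C$. The norm of a null map is null. Thus $\theta_{2n-d-1}(z)$ dies in the homotopy orbits of $W(\varnothing)$, hence in those of $E$. Lemma \ref{Finite} gives $\theta_{2n-d}(z)=0$. \qed

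\section{The Embeddings}\label{Embeddings}

What remains is metastable homotopy theory and surgery. The desuspension argument is a fiberwise version of the one in \cite{KleinModuli}, and the construction of the complement is Browder's \cite{BrowderICM}.

\subsection{Spectra with a Diagonal}

Put $\Gamma E=(NE)^{C_2}$, so that there is a fiber sequence $D_2E\to\Gamma E\to E$. A \emph{diagonal} on $E$ is a section $\delta$ of the second map. Spectra with a diagonal form a category in which colimits are computed on underlying spectra. The reduced diagonal of a based space lifts $\Sigma^\infty$ to this category. The lift has a right adjoint $R$, and $R(E,\delta)$ is the fiber of the map
\[\Omega^\infty E\to\Omega^\infty D_2E,\qquad v\mapsto Nv-\delta v.\]
For a suspension spectrum this map is the stable Hopf invariant \cite{CR}. The metastable EHP sequence says that $A\to R\Sigma^\infty A$ is $(3k-3)$-connected whenever $A$ is $(k-1)$-connected, $k\geq3$ \cite{Milgram,CR}.

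\begin{lemma}\label{Counit}
If $E$ is $k$-connective with a diagonal, $k\geq3$, then $RE$ is $(k-1)$-connected, and the counit $\epsilon\colon\Sigma^\infty RE\to E$ is $(3k-3)$-connected.
\end{lemma}

\begin{proof}
The first claim holds because $D_2E$ is $2k$-connective. Suppose that the first nonzero homotopy group of the fiber of $\epsilon$ is in degree $j$. The fiber of $D_2\epsilon$ is then $(j+k)$-connective, so the fiber of $R\epsilon$ has the same group in degree $j$. But $R\epsilon$ is left inverse to the unit of $RE$, so it is $(3k-3)$-connected.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Let $X$ be a connected finite complex of dimension at most $n$. We recall its dualizing spectrum \cite{KleinDual}, \cite[Chapter 18]{MS}. This is a local system $\omega$ with a class $z\in\pi_0(X^\omega)$. For every local system $\cE$, evaluation on $z$ and cap product with $z$ are equivalences
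\begin{equation}\label{Duality}
\mathrm{map}_X(\omega,\cE)\simeq X^\cE,\qquad \lim_X\cE\simeq X^{\omega\wedge\cE}.
\end{equation}
The system $\omega$ is built from one free cell of dimension $-p$ for each $p$-cell of $X$. A free $0$-cell has fiber $\Sigma^\infty_+\Omega X$. In particular, $\Sigma^n\omega$ is connective.

If $X$ is simply connected, then $(X,\Sigma^n\omega)$ is admissible. A finite Poincar\'e complex of formal dimension $n\geq3$ may be taken to have dimension $n$ \cite{WallPoincare}. Its $\Sigma^n\omega$ is the Spivak fibration, with fiber $S^0$, so the pair is again admissible.

Put $m=2n-d-1$, $k=m-n$ and $\cV=\Sigma^m\omega$. The cells of $\cV$ have dimensions between $k$ and $m$. Choose $C(d)$ so large that Theorem \ref{Key} holds for $d+1$, and that $\alpha(n)\geq C(d)$ forces $k\geq3$ and $m+2\leq3k-3$.

Regard $z$ as a map $S^m\to X^\cV$. Up to suspension, $\theta_m(z)$ is the image in $Z(X,\cV)$ of
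\[S^m\xrightarrow{a^m}S^{m+m\sigma}\xrightarrow{Nz}N(X^\cV),\]
and $a^m$ is the diagonal of $S^m$. Since $\theta_m(z)=0$, this composite lifts to a map $f\colon S^m\to(X^{N\cV})^{C_2}=X^{\Gamma\cV}$. By \eqref{Duality}, $f$ corresponds to a map $\delta\colon\cV\to\Gamma\cV$. Applying $\Phi$ to the lifting homotopy identifies the image of $f$ in $X^\cV$ with $z$, and so makes $\delta$ a section. The lifting homotopy itself then makes $z$ a map of spectra with a diagonal.

Apply $R$ fiberwise. We construct a system of based spaces $\mathcal A\to R\cV$, built from finitely many free cells, such that $\Sigma^\infty\mathcal A\to\cV$ is an equivalence. Suppose that $\mathcal A_j\to R\cV$ realizes the $j$-skeleton $\cV_j$, where $j<m$. The fibers are simply connected. By Lemma \ref{Counit} and the Hurewicz theorem, on each fiber we have
\[\pi_{j+1}(R\cV,\mathcal A_j)\cong\pi_{j+1}(\cV,\cV_j).\]
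The $(j+1)$-cells of $\cV$ can therefore be attached to $\mathcal A_j$.

Let $B\to X$ be the total space of $\mathcal A$. It has a section, and it is obtained from that section by attaching finitely many cells of dimension at least $k$. We have $\Sigma^\infty(B/X)\simeq X^\cV$ compatibly with diagonals. So $z$ is adjoint to a map $S^m\to R\Sigma^\infty(B/X)$, and the EHP sequence lifts it to a map of spaces $S^m\to B/X$. Let $X'$ be the mapping cone of this lift. It is a simply connected finite complex.

The homotopy pushout of $X\leftarrow B\to B/X$ is contractible. Attaching the additional cell gives
\begin{equation}\label{Pushout}
X\cup_BX'\simeq S^{m+1}=S^{2n-d}.
\end{equation}
The image of the fundamental class in $H_{m+1}(X,B;\mathbb Z)\cong\tilde H_m(B/X;\mathbb Z)$ is the Hurewicz image of $z$, up to sign.

Suppose that $X$ is simply connected. Then so is $B$. By \eqref{Duality}, cap product with this class is an isomorphism $H^p(X;\mathbb Z)\to H_{m+1-p}(X,B;\mathbb Z)$ for all $p$. Hence $(X,B)$ is a Poincar\'e pair, and by \eqref{Pushout}, so is $(X',B)$ \cite[Chapter I]{BrowderBook}. Browder's splitting theorem says that a homotopy decomposition of a closed smooth manifold of dimension at least $6$ into two simply connected Poincar\'e pairs, along a simply connected boundary, is realized by codimension zero submanifolds \cite{BrowderSplit}, \cite[Theorem 12.1]{WallBook}. The piece corresponding to $X$ misses a point of the sphere. This proves (1).

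Suppose instead that $X$ is a Poincar\'e complex. The fibers of $B\to X$ are simply connected and have suspension spectrum $S^k$, so they are homotopy $k$-spheres. Thus \eqref{Pushout} is a Poincar\'e embedding, which proves (2).

For (3) we may treat each component separately. A closed manifold is a finite Poincar\'e complex. In codimension at least $3$ and ambient dimension at least $6$, a Poincar\'e embedding of a closed PL or topological manifold in a sphere is induced by a locally flat embedding. This is the theorem of Browder, Casson, Haefliger, Sullivan and Wall \cite[\S11]{WallBook}, with \cite{RS,Pedersen} for the topological case. \qed

\begin{remark}
If the manifold in (3) is smooth, the embedding can be taken to be smooth, since we may assume that we are in the range of Haefliger's approximation theorem \cite{HaefligerApprox}.
\end{remark}

\section{The Conjectural Size of $C(d)$}\label{Sharp}

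Proposition \ref{Lower} shows that $C(d)\geq d$. Our argument is far from this bound, because the polynomial degree is multiplied at each stage of a Postnikov tower. We know of no obstruction that accounts for such growth.

\begin{conjecture}
As $\alpha(n)$ tends to infinity, $h(n)=2n-(1+o(1))\alpha(n)$.
\end{conjecture}

\end{document}
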